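\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\title{Finite-time irreversibility of the $2$D incompressible Euler equations\\ with unbounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the unforced $2$D Euler equation generates no reversible flow on $L^1\cap L^p$ for any $2\le p<\infty$, however its solutions are selected. We construct a continuum of initial vorticities, each of which has exactly one global weak solution, such that all these solutions coincide from time one onward. Their common continuation is an explicit time-periodic flow. The vorticities are compactly supported, smooth away from one point, and bounded by $C|\log|x||^{1+\varepsilon}$. They remain in every supercritical Sobolev space. As a second consequence, uniqueness holds for velocities in $C_tH^s(\R^2)$ if and only if $s\ge2$. The construction uses stable neutral vortices that amplify perturbations only during brief close encounters.
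\end{abstract}
\maketitle

\section{Introduction and main result}

The vorticity of an ideal incompressible fluid in the plane obeys
\begin{equation}\label{eq:euler}
 \partial_t\omega+\Div(u\omega)=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
The equation is invariant under $\omega(t)\mapsto\lambda\omega(\lambda t+c)$ for real $\lambda$ and $c$, and in particular under time reversal. By Yudovich's theorem \cite{Y63}, it generates a one-parameter group of bijections of $L^1\cap L^\infty$. This paper shows that no such group exists on $L^1\cap L^p$ for finite $p$.

Uniqueness extends to slowly unbounded vorticity \cite{Y95}, while existence holds in $L^1\cap L^p$ for all $p>1$ \cite{DM}. Self-similar solutions were long the main candidates for nonuniqueness in between. They underlie Vishik's theorem for the forced equation \cite{Vishik,CFMS} and the scenario of Bressan--Shen \cite{BS}. The same question motivates the large-data constructions of Choi \cite{ChoiSS} and Hou--Qin--Song--Zhang \cite{HQSZ1}. Unforced nonuniqueness was first obtained for $p$ close to one, on the torus, by Bru\`e--Colombo--Kumar \cite{BCK}. For every finite $p$ it was recently proved by Choi \cite{Choi}, Coiculescu \cite{Coi}, and Hou--Qin--Song--Zhang \cite{HQSZ2,HQSZ3}, through cascades of instabilities.

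These results raise the question whether a selection principle can restore the flow. Nonuniqueness does not rule this out. For instance, the solutions of $\dot x=|x|^{1/2}$ that never rest form a one-parameter group. Reversing time in an example of nonuniqueness gives two solutions that merge, but their initial states may have other solutions that stay apart. An obstruction to every selection requires merging solutions that are \emph{unique}.

Two requirements therefore compete. Merging needs amplification rates large enough to carry a signal through infinitely many scales in finite time. Uniqueness before and after the merging time needs such a passage to be impossible there. The distribution of vorticity is conserved, so no condition on its size can distinguish the two situations.

A \emph{weak solution} on a time interval $J$ is a distributional solution $\omega\in L^\infty_{\rm loc}(J;L^1\cap L^2)$ of \eqref{eq:euler} that is weakly continuous in $L^2$. We use two standard facts.
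\begin{enumerate}
\item Every weak solution is transported by the invertible, measure-preserving regular Lagrangian flow of its velocity \cite{DL}.
\item Smooth compactly supported data have global smooth solutions, which depend continuously on the data \cite{MB}.
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$ and let $j\ge0$ be an integer. There are weak solutions $\omega^\alpha$, $0\le\alpha\le1$, on $[0,\infty)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For all $0\le s<T$, the only weak solution on $[s,T]$ with initial value $\omega^\alpha(s)$ is $\omega^\alpha$.
\item For each $t\in[0,1)$ the functions $\omega^\alpha(t)$ are pairwise distinct, whereas
\[
 \omega^\alpha(t)=\omega^0(t)\qquad\text{for all $t\ge1$ and all $\alpha$.}
\]
The solution $\omega^0$ is periodic in time.
\item Each $\omega^\alpha(t)$ has mean zero, is supported in $\{|x|\le1/2\}$, and is smooth on $\{x\ne0\}$. Moreover,
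\[
 |\omega^\alpha(t,x)|\le C\bigl|\log|x|\bigr|^{1+\varepsilon},\qquad
 \omega^\alpha\in C([0,\infty);W^{\sigma,p}(\R^2))
\]
whenever $1\le p<\infty$ and $0\le\sigma<2/p$.
\item The differences satisfy $\sup_t\|\omega^\alpha(t)-\omega^0(t)\|_{C^j(\R^2)}\le C\alpha$.
\end{enumerate}
\end{theorem}

\begin{corollary}[No reversible flow]\label{cor:flow}
Let $2\le p<\infty$. Assign to each $\omega_0\in L^1\cap L^p$, by any rule, a weak solution $t\mapsto\mathcal S_t\omega_0$ with that datum. Then $\mathcal S_t$ fails to be injective for every $t>0$. In particular, there is no one-parameter group on $L^1\cap L^p$ whose orbits are weak solutions.
\end{corollary}

\begin{corollary}[The Sobolev threshold]\label{cor:sobolev}
Solutions of the unforced Euler equation with velocity in $C([0,T];H^s(\R^2))$, $s\ge0$, are determined by their initial values if and only if $s\ge2$.
\end{corollary}

\begin{remark}
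There is no dissipation: each $\omega^\alpha$ conserves energy and the distribution of vorticity. By (i), every precompact approximation scheme whose limit points are weak solutions converges to $\omega^\alpha$ when started from $\omega^\alpha(0)$. Vanishing viscosity is one example. Every such scheme forgets $\alpha$ in the limit for $t\geq1$.
\end{remark}

\begin{remark}
The data are special, and we make no claim about generic behavior. Corollary~\ref{cor:sobolev} concerns solutions that stay in $H^s$. It does not decide whether an $H^2$ datum can have two solutions that leave $H^2$.
\end{remark}

We work in reversed time, where merging becomes branching. The periodic flow consists of levels $n\ge n_0$ at radii $r_n\to0$. Each level contains two kinds of linearly stable vortices with zero circulation. A thin circular jet carries one kind past the other at a time $t_n\downarrow0$. During this encounter, a Kelvin wave of positive energy resonates with one of negative energy, and both grow. The encounters are timed so that level $n$ hands its perturbation to level $n-1$. A signal can thus leave the origin at time zero.

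Away from this accumulation of encounters, the growth rate of level $n$ is $o(\log(1/r_n))$, although its vorticity is much larger than $\log(1/r_n)$. This permits an Osgood-type uniqueness argument. The branching solutions stay within a power of $r_n$ of the periodic flow at level $n$. Hence the uniqueness argument applies to them as well, and they keep their Sobolev regularity.

The closest earlier work is \cite{HQSZ3}. It uses stationary arrays of unstable two-layer neutral vortices that communicate through their quadrupole moments. It also proves a sharp uniqueness criterion for such stationary data. The passage of a vanishing seed from fine to coarse scales is common to \cite{Choi,Coi,HQSZ2,HQSZ3}; see also \cite{Lorenz,CP}. The main theorems of \cite{Choi,Coi,HQSZ2,HQSZ3} assert neither uniqueness from the states reached after branching nor persistence of Sobolev regularity up to the critical exponent. The new ingredients here are an instability that an exact unforced solution switches on and off, and a uniqueness proof that exploits this.

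Placing neutral vortices in rigidly moving parts of a steady flow is an idea of Crouseilles--Faou \cite{CF}; see also \cite{EFR}. Two-layer neutral vortices were analyzed by Flierl \cite{Flierl}. Our stability proof for them uses Arnold's method \cite{Arnold} and the formula of Smith--Rosenbluth \cite{SR}. Instability by resonance of waves with opposite energies is classical \cite{Cairns}. The relay between successive modes recalls counterexamples to backward uniqueness for linear equations \cite{Miller}.

Section~\ref{sec:linear} constructs the periodic flow and studies its linearization. Section~\ref{sec:unique} proves uniqueness. Section~\ref{sec:branch} constructs the branching solutions and concludes. Appendix~\ref{app:vortex} treats a single vortex.

\section{The periodic flow and its linear response}\label{sec:linear}

We identify $\R^2$ with $\C$ and write $u=\nabla^\perp\psi$, where $\Delta\psi=\omega$.

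\subsection{A stable neutral vortex}
Let $\Theta(r)$ be a radial vorticity with angular velocity $\Omega(r)$, and set $d\mu=-\frac12\Theta'(r)\,dr$. Consider perturbations $-\Theta'\xi/r$, where $\xi=\sum_{m\neq0}\xi_m(r)e^{im\theta}$ is real. The linearized equation is $\partial_t\xi+\Omega\partial_\theta\xi=-\partial_\theta\psi$. For $m\ge1$ we have $\psi_m=-G_m\xi_m/m$, and therefore $\partial_t\xi_m=-iH_m\xi_m$, where
\begin{equation}\label{eq:H}
 H_m=m\Omega-G_m,\qquad G_m\xi(r)=\int\Bigl(\frac{\min(r,s)}{\max(r,s)}\Bigr)^m\xi(s)\,d\mu(s).
\end{equation}
The exterior field of the second mode is determined by $Q(\xi_2)=\int\xi_2r^2\,d\mu$.

\begin{lemma}[The vortex]\label{lem:vortex}
There is a smooth $\Theta$ with zero circulation, constant for $r\le1/2$ and zero for $r\ge5$, with the following properties on $L^2(|\mu|)$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For $m\ge2$, the operator $H_m$ is self-adjoint for a Hilbert norm $|\cdot|_m$, equivalent to the usual norm uniformly in $m$.
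\item $\|e^{itH_1}\|\le C(1+t^2)$.
\item The spectrum of $H_2$ consists of simple eigenvalues $\lambda_+>\lambda_->0$ and two compact sets $\Sigma_0,\Sigma_1$. The following six sets are pairwise disjoint:
\[
 \frac{\Sigma_0}{\lambda_+}\cup\frac{\Sigma_0}{\lambda_-},\quad
 \Bigl\{\frac{\lambda_-}{\lambda_+}\Bigr\},\quad\{1\},\quad
 \frac{\Sigma_1}{\lambda_+},\quad\Bigl\{\frac{\lambda_+}{\lambda_-}\Bigr\},\quad\frac{\Sigma_1}{\lambda_-}.
\]
\item Let $\Pi_\pm,\Pi_0$ be the spectral projections for $\lambda_\pm,\Sigma_0$. The numbers $R_\pm=Q(\Pi_\pm r^2)$ satisfy $R_+>0>R_-$.
\end{enumerate}
The norm $\|Q\Pi_0\|$ can be made arbitrarily small, while $\lambda_\pm$, $|R_\pm|$, the mass of $|\mu|$, and the constants in \textup{(a)} stay in a compact subset of $(0,\infty)$.
\end{lemma}

The proof is in Appendix~\ref{app:vortex}. We fix such a profile with $\|Q\Pi_0\|$ small, and put $k_\pm=(\lambda_\mp/|R_\pm|)^{1/2}$ and $c_0=3/(k_+k_-)$.

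\subsection{The periodic flow}
Fix an integer $M\ge4$ and $0<\delta<1/100$. \emph{Symmetric} means invariant under rotation by $2\pi/M$. For $n\ge n_0$ define
\begin{equation}\label{eq:parameters}
\begin{gathered}
 S_n=n^{1+4\delta},\qquad r_n=e^{-S_n},\qquad L_n=n^{1+4\delta}-(n-1)^{1+4\delta},\qquad d_n=n^{-1-\delta},\qquad \Lambda_n=n^{5\delta},\\
 \rho_n=\frac{d_n}{\Lambda_n},\qquad \nu_n=\frac{\Lambda_n^5}{d_n},\qquad
 \kappa_n=\frac{\sqrt{\Lambda_n}}{d_n},\qquad t_n=\frac1{10}\sum_{k>n}d_k\asymp n^{-\delta}.
\end{gathered}
\end{equation}
The integer $n_0$ is chosen last. Constants are independent of $n$ and $n_0$ unless stated otherwise. The symbols $o(1)$ and $\ll$ refer to $n_0\to\infty$, uniformly in $n\ge n_0$. We write $P_n$ for any quantity bounded by $Cn^C$. The exponents are chosen so that
\begin{equation}\label{eq:relations}
 \log n\ll\sqrt{\Lambda_n}\ll L_n\ll\Lambda_n,\qquad
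 \kappa_n\ll S_n,\qquad \kappa_n-\kappa_{n-1}\ll L_n,\qquad (\nu_n-\nu_{n-1})d_n\ll1.
\end{equation}
All estimates concern time intervals of length at most $2$.

Let $\chi\in C_c^\infty(-\frac12,\frac12)$ equal one on $[-\frac14,\frac14]$. The rescaled level $\bar\omega_n$ is the sum of three parts. The first is the vorticity $\mathcal J$ of the jet $\chi((|z|-1)/d_n)\,iz$. The other two consist of $M$ vortices $A\Theta(|z-z_0|/\rho_n)$ each:
\[
\begin{array}{lll}
 \text{type }V:&A=A_V=\nu_n/\lambda_+,&z_0=e^{i(t-t_n)}e^{2\pi il/M},\\[2pt]
 \text{type }W:&A=A_W=-\nu_n/\lambda_-,&z_0=(1+d_n)e^{2\pi il/M},
\end{array}
\qquad 0\le l<M.
\]
Each vortex induces no velocity outside its own disk. Those of type $V$ lie where the jet rotates rigidly, and those of type $W$ lie where it vanishes. Thus $\bar\omega_n$ solves \eqref{eq:euler}. Its velocity $\bar u_n$ is supported in $\{||z|-1|\le2d_n\}$, well inside the annulus $\A=\{1/2\le|z|\le2\}$. Its flow maps are compositions of explicit differential rotations. Derivatives of any fixed order of these maps, and of $\bar\omega_n$, are bounded by $P_n$. Since the velocity supports are disjoint,
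\[
 \bar\omega(t,z)=\sum_{n\ge n_0}\bar\omega_n(t,z/r_n)
\]
is a weak solution with period $2\pi/M$.

Let $\Delta_n(t)$ be the least distance between centers of different types in $\bar\omega_n(t)$, and set
\[
 g_n(t)=c_0\nu_n\rho_n^4\,\Delta_n(t)^{-4}.
\]
This will be the growth rate caused by the encounter. For $0\le t\le t_{n_0}$,
\begin{equation}\label{eq:g}
 g_n(t)=(1+o(1))\frac{c_0\Lambda_n}{d_n}\frac1{(1+s_n^2)^2},\qquad s_n=\frac{t-t_n}{d_n}.
\end{equation}

A perturbation $w$ of level $l$ acts on level $k\neq l$ through the rescaled velocity
\[
 f_{kl}[w](z)=\frac{r_l}{r_k}(K*w)(r_kz/r_l).
\]
Suppose $w$ is symmetric, has mean zero, and is supported in $\A$. Then the nonconstant terms of its stream function off $\A$ begin with the powers $z^{\pm M}$. Hence, on $\A$,
\begin{equation}\label{eq:far}
 |f_{kl}[w]|\le C\|K*w\|\cdot
 \begin{cases}(r_k/r_l)^{M-2},&l<k,\\ (r_l/r_k)^{M+2},&l>k.\end{cases}
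\end{equation}
Here the norm may be that of $L^2(\R^2)$ or that of $L^\infty(\R^2\setminus\A)$. The same bounds hold for derivatives, and the first holds on the whole disk $|z|\le2$.

\subsection{Linear response of one level}\label{subsec:level}
We drop the index $n$, except in $P_n$. Given a divergence-free $f\in L^\infty_tL^2(\A)$, consider
\begin{equation}\label{eq:linear}
 \partial_tv+\bar u\cdot\nabla v=-(K*v+f)\cdot\nabla\bar\omega.
\end{equation}
We use only solutions of the following form, which the equation preserves. On each vortex, $v=-A\Theta'(r)\xi/r$ at the point $z_0+\rho re^{i\theta}$. The remaining part $e$ has mean zero and is supported in the \emph{edge} $\{d/4\le||z|-1|\le d/2\}$ of the jet.

On a vortex, let $F$ be the sum of $f$ and the velocities of all other parts of $v$. Let $\varsigma=1$ for type $V$ and $\varsigma=0$ for type $W$. Let $p=\int v\,(z-z_0)$ be the dipole moment of the vortex. Then
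\begin{equation}\label{eq:components}
\begin{gathered}
 \dot\xi_m=-i(AH_m+m\varsigma)\xi_m+\rho^{-1}(rF_r)_m,\qquad
 \dot p=i\varsigma p+A\int\Theta(|z-z_0|/\rho)F,\\
 \partial_te+\chi\,\partial_\theta e=-(K*v+f)_r\,\mathcal J'.
\end{gathered}
\end{equation}
The last line uses polar coordinates about the origin. In $\dot p$, the self-induced terms cancel because $K$ is odd. Harmonic parts of $F$ do not contribute to $\dot p$ either, by the mean-value property and neutrality.

The modes $m=\pm1$ act outside their vortex only through $p$. Thus the variables
\[
 Z_0=\bigl(\,(\xi_m)_{m\ge2}\text{ and }n^{10}p\text{ for each vortex},\quad\Lambda^{-1/2}e\,\bigr)
\]
satisfy a closed system. On vortices of types $V$ and $W$, respectively, define the resonant amplitudes
\[
 x=k_+Q(\Pi_+\xi_2),\qquad y=-ik_-\overline{Q(\Pi_-\xi_2)}.
\]
On each type we use a constant multiple of $\sum_m|\xi_m|_m^2$ as squared norm, chosen so that the resonant components have norms $|x|$ and $|y|$. We measure $e$ in $L^2$, take the real Hilbert sum, and divide the norm by $\sqrt M$.

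Let $\mathsf S$ be the skew-adjoint operator formed by the terms $-iAH_m$, the terms $-im\varsigma$ with $m\ge3$, and the transport of $e$. We estimate the other terms using $\nu\rho^4=\Lambda d^3$.

\emph{The edge.} We have $|\mathcal J'|\le Cd^{-2}$. Each angular mode of $(K*e)_r$ is bounded on the edge by $Cd^{1/2}$ times the $L^2$ norm of the same mode of $e$. So the action of $e$ on itself has norm $O(1/d)$. Apart from its dipole, a vortex induces a velocity $O(\nu\rho^4|z-z_0|^{-3})\|Z_0\|$. This contributes $O(\Lambda/d)\|Z_0\|$ to $\partial_te$ in $L^2$. Conversely, $|\nabla K*e|\le C\|e\|_2/d$ on the vortices, and the forcing of the modes $m\ge2$ is bounded by $C\sup|\nabla F|$. With the weight $\Lambda^{-1/2}$, both couplings are $O(\kappa)$. The action of the dipoles is $O(1)$ because of their weight.

\emph{Two vortices.} The second mode of a vortex has the exterior stream function
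\[
 -A\rho^4\re\bigl(\overline{Q(\xi_2)}(z-z_0)^{-2}\bigr).
\]
At another vortex, with center $z_0'$, a stream function $\re(\beta(z-z_0')^2)$ contributes $-i\beta r^2$ to $\dot\xi_2'$. With $D=\pm(z_0'-z_0)$, the coupling of second modes is therefore
\begin{equation}\label{eq:coupling}
 \dot\xi_2'=\dots+3iA\rho^4D^{-4}\,\overline{Q(\xi_2)}\,r^2.
\end{equation}
The higher multipoles and Taylor terms together have norm $O(\nu\rho^5d^{-5})=O(1/d)$. Couplings between vortices at distance of order one are $O(1)$.

\emph{Removal of nonresonant terms.} Let $\mathsf C(t)$ collect the terms \eqref{eq:coupling} over all pairs of different types. Use the coordinate $\xi_2$ on type $V$ and $\bar\xi_2$ on type $W$. In these coordinates $\mathsf C$ is complex linear, and $\mathsf S$ equals $-i\nu H_2/\lambda_\pm$. Let $\mathsf C'$ be the block-diagonal part of $\mathsf C$ with respect to the six spectral sets of Lemma~\ref{lem:vortex}(c).

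If bounded operators $B_1,B_2$ have disjoint spectra, then $X\mapsto B_1X-XB_2$ is invertible \cite{Ros}. Hence there is an operator $\mathsf N(t)$, acting on the second modes only, with
\[
 \mathsf S\mathsf N-\mathsf N\mathsf S=\mathsf C-\mathsf C',\qquad
 \|\mathsf N\|+d\|\dot{\mathsf N}\|\le\frac{C\Lambda}{\nu d}=C\Lambda^{-4}.
\]
Set $Z=(1+\mathsf N)Z_0$. In the equation for $Z$, the operator $\mathsf C$ is replaced by $\mathsf C'$, up to an error $O(1/d)$.

Only two of the six sets occur for both types, so $\mathsf C'$ has two nonzero blocks. The block associated with $\Sigma_0$ has norm at most $g/2+O(1)$, since $\|Q\Pi_0\|$ is small. On the block associated with $\{1\}$, formula \eqref{eq:coupling} and the signs of $R_\pm$ give, for a nearest pair,
\begin{equation}\label{eq:xy}
 \dot x=-i\nu x+c_0\nu\rho^4D^{-4}y,\qquad \dot y=-i\nu y+c_0\nu\rho^4\bar D^{-4}x.
\end{equation}
The coupling matrix is Hermitian, with eigenvalues $\pm g$.

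\begin{proposition}[One level]\label{prop:level}
Solutions of \eqref{eq:linear} have the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item We have $|K*v|\le P_n\|Z\|$ outside $\A$, and
\[
 \Bigl|\frac d{dt}\|Z\|\Bigr|\le(g+C_1\kappa)\|Z\|+P_n\|f\|_{L^2(\A)}.
\]
If all modes $\xi_1$ vanish at time $s$, then $\|v(t)\|_2\le P_n\sup(\|Z\|+\|f\|_{L^2(\A)})$, with the supremum taken between $s$ and $t$.
\item If $v$ and $f$ are symmetric and $|t-t_n|\le d/10$, there is an orthogonal splitting $Z=(a,b)$, with $a\in\C$, in which
\begin{equation}\label{eq:ab}
\begin{aligned}
 \dot a&=(g-i\nu)a+O(1/d)a+O(\kappa)b+\Psi_a,\\
 \dot b&=\mathsf Bb+O(\kappa)a+\Psi_b.
\end{aligned}
\end{equation}
Here $\Psi$ is the contribution of $f$, and the $O$ symbols denote real-linear operators. The operator $\mathsf B$ is the sum of a fixed skew-adjoint operator and a bounded operator with quadratic form at most $\frac23g$.
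\end{enumerate}
\end{proposition}

\begin{proof}
The first two bounds in (a) follow from the preceding estimates. For the third, apply Duhamel's formula and Lemma~\ref{lem:vortex}(b) to $\xi_1$. For (b), take the pair near the positive real axis, with $D=1+d-e^{i(t-t_n)}$ and $\vartheta=\arg D$. In terms of the resonant components of $Z$, put
\begin{equation}\label{eq:a}
 a=(x+e^{-4i\vartheta}y)/\sqrt2.
\end{equation}
Let $b$ consist of $(x-e^{-4i\vartheta}y)/\sqrt2$ and all other components. Then \eqref{eq:ab} follows from \eqref{eq:xy}, since $\dot\vartheta=O(1/d)$ and $\kappa\ll g$.
\end{proof}

\begin{lemma}[Forcing in divergence form]\label{lem:forced}
Let $F\in L^\infty_tL^2$. If $\partial_tq+\bar u\cdot\nabla q=\Div F$ and $q(s)=0$, then
\begin{equation}\label{eq:q}
 \|K*q(t)\|_2\le P_n\sup_{t'}\|F(t')\|_2.
\end{equation}
If $h$ is bounded, has mean zero and compact support, vanishes at time $s$, and solves
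$\partial_th+\bar u\cdot\nabla h+(K*h)\cdot\nabla\bar\omega=\Div F$, then
\begin{equation}\label{eq:h}
 \|K*h(t)\|_2\le P_n\sup_{t'}\Bigl[\exp\Bigl|\int_{t'}^t(g+C_1\kappa)\Bigr|\;\|F(t')\|_2\Bigr].
\end{equation}
In both suprema, $t'$ lies between $s$ and $t$.
\end{lemma}

\begin{proof}
By Duhamel's formula, $q$ is the divergence of a time integral of pushforwards of $F$ by the flow of $\bar u$. Since $K*\Div$ is bounded on $L^2$, this gives \eqref{eq:q}. The function $v=h-q$ solves \eqref{eq:linear} with zero data and $f=K*q$. Proposition~\ref{prop:level}(a) then gives \eqref{eq:h}.
\end{proof}

\subsection{Transfer between consecutive levels}
Let $n>n_0$. On $I_n=[t_n,t_{n-1}]$, define
\[
 E_1(t)=\exp\int_{t_n}^tg_n,\qquad E_2(t)=\exp\int_{t_n}^tg_{n-1},\qquad E(t)=\exp\int_{t_n}^t\max(g_n,g_{n-1}).
\]
As a function of $s=s_n\in[0,\frac1{10}]$, the quantity $d_n(g_n-g_{n-1})/(c_0\Lambda_n)$ converges in $C^1$ to
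\[
 (1+s^2)^{-2}-\bigl(1+(s-\tfrac1{10})^2\bigr)^{-2}.
\]
This function has strictly negative derivative and vanishes at $s=\frac1{20}$. So $g_n-g_{n-1}$ is decreasing, with a single zero $t_*$ near the midpoint of $I_n$. With $E_*=E(t_{n-1})$, we obtain
\begin{equation}\label{eq:gap}
 e^{c\Lambda_n}\le E_*\le e^{C\Lambda_n},\qquad E_1(t_{n-1})+E_2(t_{n-1})\le e^{-c\Lambda_n}E_*.
\end{equation}

\begin{lemma}[Transfer]\label{lem:transfer}
Let $v$ be a symmetric solution of \eqref{eq:linear} at level $n$ on $I_n$, with $f=0$. Suppose $|a(t_n)|=1$ and $\|Z(t_n)\|\le2$. Put $\mathfrak m=\int v\,z^M$. Let $v'$ solve \eqref{eq:linear} at level $n-1$, with $v'(t_n)=0$ and $f=-\nabla^\perp\re(\mathfrak m z^{-M})$. Then
\[
 |a'(t_{n-1})|\ge n^{-C}E_*,\qquad \|b'(t_{n-1})\|=o(1)\,|a'(t_{n-1})|.
\]
\end{lemma}

\begin{proof}
The parameters of the two levels have ratios $1+o(1)$. We omit their indices in estimates.

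\emph{Step 1: unforced solutions.} Since $\kappa^2/g=O(1/d)$, system \eqref{eq:ab} gives
\begin{equation}\label{eq:sharp}
 \frac d{dt}\|Z\|\le(g+C/d)\|Z\|+\|\Psi\|.
\end{equation}
When $\Psi=0$, the ratio $\zeta=\|b\|/|a|$ satisfies $\dot\zeta\le-\frac14g\zeta+C\kappa$ as long as $\zeta\le3$. For the given solution $v$ it follows that $\zeta\le2e^{-c\Lambda(t-t_n)/d}+C\Lambda^{-1/2}$. Hence $|a|\asymp\|Z\|\asymp E_1$ on $I_n$. On the middle half of $I_n$,
\begin{equation}\label{eq:cone}
 \|b\|=o(|a|),\qquad \dot a/a=g_n-i\nu_n+O(1/d).
\end{equation}

Let $Z^*=(a^*,b^*)$ solve the adjoint system at level $n-1$, with $|a^*|=1$ and $b^*=0$ at time $t_{n-1}$. The same argument backward in time gives, on $I_n$,
\begin{equation}\label{eq:adjoint}
 \|b^*\|=o(|a^*|),\qquad \dot a^*/a^*=-g_{n-1}-i\nu_{n-1}+O(1/d).
\end{equation}
The real-linear map $a^*(t_{n-1})\mapsto a^*(t_*)$ is thus injective. We may therefore prescribe the argument of $a^*(t_*)$.

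\emph{Step 2: the jets.} Let $e_M$ be the part of $e$ in the angular modes $\pm M$, and put $\mathfrak e=d^{1/2}\|e_M\|_2$. Then $C\mathfrak e$ bounds $|\int e\,z^M|$. It also bounds the derivatives of $K*e_M$ on the vortices, where the stream function is a combination of the powers $z^{\pm M}$ and their conjugates. By \eqref{eq:components},
\[
 \dot{\mathfrak e}\le\frac Cd(\mathfrak e+U),
\]
where $U$ bounds the modes $\pm M$, on the edge, of the radial velocity not induced by $e$.

For $v$, these modes are given by moments of the vortex parts against $z^{\pm M}$. So $U\le C\nu\rho^4E_1$. Since $\int_{t_n}^tE_1\le CdE_1(t)/\Lambda$, we get $\mathfrak e\le C\Lambda^{-1}\nu\rho^4E_1+P_n$. Taylor expansion of $z^M$ at the centers now yields
\begin{equation}\label{eq:moment}
 \mathfrak m=4\pi M\tbinom M2\rho^4\bigl(A_V\overline{Q_V}+A_W\overline{Q_W}\bigr)+o(\nu\rho^4E_1)+O(P_n).
\end{equation}
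Here $Q_V,Q_W$ are the values of $Q(\xi_2)$ for the pair near $z=1$.

At level $n-1$, let $e^0$ be the response of the jet alone to $f$, with zero data. It has only the modes $\pm M$, and it obeys the same bound on $\mathfrak e$. Its contribution to $Z'(t_{n-1})$ is at most $P_nE_1(t_{n-1})$, which is negligible by \eqref{eq:gap}. We replace $v'$ by $v'-e^0$. This function is forced only on the vortices, by the field $f+K*e^0$, which is harmonic there. Its forcing term therefore satisfies
\[
 \|\Psi\|\le C\nu\rho^4E_1+P_n.
\]

\emph{Step 3: the resonant input.} Near $z=1$, the quadratic Taylor coefficient of $-\mathfrak mz^{-M}$ is a negative multiple of $\mathfrak m$, up to a factor $1+o(1)$. By \eqref{eq:moment}, each emitting vortex thus acts on each receiving vortex as in \eqref{eq:coupling}, with $D^{-4}$ replaced by one positive constant. As in \eqref{eq:xy}, pairs of different types force $(x',y')$ by $c_1\nu\rho^4(y,x)$, with $c_1>0$. Pairs of the same type contribute multiples of $\bar x$ and $\bar y$. Using \eqref{eq:a} and \eqref{eq:cone}, we find on the middle half of $I_n$ that
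\[
 \Psi_a=\nu\rho^4\bigl(c_2a+c_3\bar a+o(|a|)\bigr),\qquad c_2=\frac{c_1}2\bigl(e^{4i\vartheta}+e^{-4i\vartheta'}\bigr).
\]
The coefficients $c_2,c_3$ are bounded, with time derivatives $O(1/d)$. Since $|\vartheta|,|\vartheta'|\le0.11$, we have $|c_2|\ge c_1/2$.

\emph{Step 4: integration.} By duality,
\[
 \langle Z',Z^*\rangle(t_{n-1})=\int_{I_n}\langle\Psi,Z^*\rangle\,dt.
\]
The term $P_n$ in $\Psi$ contributes at most $P_nE_2(t_{n-1})$, which is again negligible. In the rest, substitute $t=t_*+\sigma d/\sqrt\Lambda$. The integrand is bounded by $C\nu\rho^4E_*e^{-c\sigma^2}$. For bounded $\sigma$, relations \eqref{eq:cone}, \eqref{eq:adjoint}, and \eqref{eq:relations} give
\[
 (a\overline{a^*})(t)=(a\overline{a^*})(t_*)\,e^{-c_4\sigma^2}(1+o(1)),\qquad |a\overline{a^*}|(t_*)\asymp E_*,
\]
for a constant $c_4>0$. The product $\bar a\overline{a^*}$ has the same form, with an additional oscillation in $\sigma$ of frequency $(\nu_n+\nu_{n-1})d/\sqrt\Lambda\to\infty$. Its integral in $\sigma$ is $o(E_*)$.

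Choose the argument of $a^*(t_*)$ so that $c_2a\overline{a^*}>0$ at $t_*$. Then
\[
 |a'(t_{n-1})|\ge c\,\Gamma,\qquad \Gamma=\nu\rho^4d\Lambda^{-1/2}E_*.
\]
By \eqref{eq:sharp} and the same Gaussian bound, $\|Z'(t)\|\le C\Gamma E_2(t)/E_2(t_{n-1})$ on $I_n$. Insert this in the equation for $b'$, whose own growth rate is at most $\frac23g_{n-1}$. The term $O(\kappa)a'$ contributes $O(\Lambda^{-1/2}\Gamma)$ at time $t_{n-1}$. The term $\Psi_b$ contributes $O(e^{-c\Lambda}\Gamma)$. This proves the lemma.
\end{proof}

\section{Uniqueness away from the accumulation of encounters}\label{sec:unique}

Call a weak solution \emph{layered} if it has the form $\omega=\sum_{k\ge n_0}\omega_k(t,z/r_k)$, where each summand is symmetric, has mean zero, is transported by $K*\omega$, and satisfies
\begin{equation}\label{eq:layered}
 \operatorname{supp}\omega_k\subset\{||z|-1|\le1/4\},\qquad \|\omega_k-\bar\omega_k\|_{C^1}\le r_k^{1/2}.
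\end{equation}
In the next theorem, the competing solution is not assumed to have any of this structure.

\begin{theorem}[Uniqueness]\label{thm:unique}
Let $J$ be a compact subinterval of $(0,2\pi/M]$, or a translate of one by a multiple of $2\pi/M$. If a weak solution $\tilde\omega$ and a layered solution $\omega$ on $J$ agree at one time $t_0\in J$, then they agree on $J$.
\end{theorem}

\begin{proof}
For large $k$ we have $\Delta_k\ge ct_k$ on $J$. Hence $g_k\le C\Lambda_kd_k^3t_k^{-4}\to0$ there. By \eqref{eq:relations}, there is a number $B=B(J,n_0)$ such that
\begin{equation}\label{eq:tame}
 g_k+C_1\kappa_k\le BS_k\quad\text{on $J$, for all }k\ge n_0.
\end{equation}
Transport the summands of $\omega(t_0)$ by the flow of $\tilde\omega$. This gives $\tilde\omega=\sum\tilde\omega_k(t,z/r_k)$, with $\|\tilde\omega_k\|_{L^1\cap L^\infty}\le P_k$. In particular, the velocity of $\tilde\omega$ is bounded. Put $h_k=\tilde\omega_k-\omega_k$.

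We work on one side of $t_0$. For a large parameter $\sigma$, define
\[
 \ell(t)=\exp\bigl(-\sigma e^{-B|t-t_0|}\bigr),\qquad \epsilon_k(t)=(\ell(t)/r_k)^{3/2}.
\]
Say that level $k$ is \emph{resolved} at time $t$ if $r_k\ge\ell(t)e^{L_k/8}$. In that case $\epsilon_k\le e^{-3L_k/16}$. The resolved levels form a finite initial segment, which shrinks as $|t-t_0|$ grows. We claim that, while $k$ is resolved,
\begin{enumerate}[label=(\alph*)]
\item $\|K*h_k\|_2\le\epsilon_k$;
\item $\tilde\omega_k$ is supported in $\A$;
\item in physical variables, all levels $l>k$ of $\tilde\omega$ are supported in $\{|z|\le r_k/8\}$.
\end{enumerate}
These finitely many conditions hold strictly at $t_0$. By continuity, it suffices to assume them up to some time and improve them.

Fix a resolved level $k$, and let $f=\sum_{l\ne k}f_{kl}[h_l]$. If $l$ is resolved, the mean-value property gives $|K*h_l(z)|\le C\epsilon_l\min(1,|z|^{-1})$ for $|z|\le1/4$ and for $|z|\ge4$. Therefore, on $\A$,
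\[
 |f_{kl}[h_l]|\le C\min(r_k/r_l,r_l/r_k)^{1/2}\epsilon_k.
\]
If $l$ is not resolved, then $l>k$. We use only (c) and the $L^1$ bound:
\[
 |f_{kl}[h_l]|\le P_l(r_l/r_k)^2\le P_le^{-L_l/2}e^{3L_l/16}\epsilon_k.
\]
Summation gives $|f|\le e^{-L_k/4}\epsilon_k$ on $\A$.

Let $u_k,\tilde u_k$ be the two full velocities, rescaled to level $k$. On $\A$ we have $\tilde u_k-u_k=K*h_k+f$. Also $|u_k-\bar u_k|\le Cr_k^{1/2}$ there, by \eqref{eq:far} and \eqref{eq:layered}. The equation
\[
 \partial_th_k+\tilde u_k\cdot\nabla h_k=-(K*h_k+f)\cdot\nabla\omega_k
\]
and the monotonicity of $\epsilon_k$ give $\|h_k\|_2\le P_k\epsilon_k$. It follows that $\|K*h_k\|_\infty\le C\|h_k\|_4\le P_k\epsilon_k^{1/2}$.

Rewrite this equation as $\partial_th_k+\bar u_k\cdot\nabla h_k+(K*h_k)\cdot\nabla\bar\omega_k=-\Div F$, where
\[
 F=(\tilde u_k-\bar u_k)h_k+(K*h_k)(\omega_k-\bar\omega_k)+f\omega_k.
\]
The preceding bounds give $\|F\|_2\le P_ke^{-L_k/16}\epsilon_k$. While $k$ is resolved, the logarithmic growth rate of $\epsilon_k$ is $\frac32B\log(1/\ell)\ge BS_k$. Thus \eqref{eq:h} and \eqref{eq:tame} yield
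\[
 \|K*h_k\|_2\le P_ke^{-L_k/16}\epsilon_k\le\epsilon_k/2.
\]
The factor $P_k$ is independent of $B$ and $\sigma$, so one choice of $n_0$ works for all $J$. This improves (a).

A particle of level $k$ that lies in $\A$, but outside $\{||z|-1|\le1/4\}$, has rescaled speed $|\tilde u_k-\bar u_k|=o(1)$. This improves (b). Finally, consider the physical disk $|z|\le r_k/8$. The levels $l\le k$ induce a velocity $o(r_k)$ there, by (a), \eqref{eq:far}, and \eqref{eq:layered}. The levels $l>k$ induce at most $\sum_{l>k}P_lr_l=o(r_k)$, by the inequality $\|K*w\|_\infty\le C\|w\|_1^{1/2}\|w\|_\infty^{1/2}$. Their particles start in $|z|\le2r_{k+1}$, so (c) improves as well.

The claim follows. For fixed $k$ and large $\sigma$, level $k$ is resolved throughout $J$. Letting $\sigma\to\infty$ in (a) gives $h_k=0$.
\end{proof}

\section{Branching and irreversibility}\label{sec:branch}

It remains to show that uniqueness does fail at time zero, within the layered class.

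\begin{theorem}[Branching]\label{thm:branch}
There are pairwise distinct layered solutions $\omega_\alpha$, $0\le\alpha\le1$, on $(-\infty,t_{n_0}]$ that equal $\bar\omega$ for $t\le0$. Their levels satisfy
\begin{equation}\label{eq:branchbound}
 \|\omega_{\alpha,k}(t)-\bar\omega_k(t)\|_{H^M}\le C(n_0)\,\alpha\,r_k^{M-13/4}.
\end{equation}
\end{theorem}

We seed the finest level of a finite truncation, follow the perturbation outward one encounter at a time, and then remove the truncation.

\subsection{Finite truncations}
Keep the levels $n_0\le k\le N$ and start at time $t_N$. Add $\eta v_*$ to level $N$, where $\eta\ge0$. Here $v_*$ is the smooth symmetric perturbation made of the two resonant modes, with $x=y=1$. The resulting Euler solution is smooth and symmetric. Write its transported, rescaled levels as $\bar\omega_k+w_k$. On $\A$, the rescaled velocity is $\bar u_k+U_k$, where
\[
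 U_k=K*w_k+f_k,\qquad f_k=\sum_{l\ne k}f_{kl}[w_l].
\]
Split $w_k=v_k+q_k$ by solving
\begin{equation}\label{eq:v}
 \partial_tv_k+\bar u_k\cdot\nabla v_k=-U_k\cdot\nabla\bar\omega_k,\qquad v_k(t_N)=w_k(t_N).
\end{equation}
Then $v_k$ solves \eqref{eq:linear} with $f=f_k+K*q_k$. As long as $w_k$ is supported in $\A$, the remainder solves $\partial_tq_k+\bar u_k\cdot\nabla q_k=-\Div(U_kw_k)$. Let $Z_k$ be the state of $v_k$, and define
\[
 \varpi_k(t)=r_k^{3-M}e^{-C_1\kappa_kt},\qquad Y_k=\varpi_k\|Z_k\|,\qquad Y=\sum_kY_k,\qquad Y^*(t)=\sup_{[t_N,t]}Y.
\]
These quantities are continuous in $(t,\eta)$.

\begin{lemma}[Nonlinear closure]\label{lem:closure}
While $Y^*\le1$, each $w_k$ is supported in $\{||z|-1|\le1/4\}$, and
\begin{equation}\label{eq:closure}
 \|w_k\|_{H^M}\le r_k^{M-13/4}Y^*,\qquad \|K*q_k\|_2\le r_k^{M-11/4}(Y^*)^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\beta_k=r_k^{M-25/8}Y^*$. Assume the support condition and $\|K*w_k\|_2\le\beta_k$ for all $k$. Both hold strictly at $t_N$ when $\eta>0$. By \eqref{eq:far}, $\|f_k\|_{C^M(\A)}\le Ce^{-L_k}\beta_k$. The transport equation for $w_k$ gives $\|w_k\|_2\le P_k\beta_k$. Since $\|w_k\|_\infty\le P_k$, we get $|U_k|\le P_k\beta_k^{1/2}=o(1)$ on $\A$. This improves the support condition.

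By \eqref{eq:q}, $\|K*q_k\|_2\le P_k\beta_k^{3/2}$. This implies the second bound in \eqref{eq:closure}, because $M\ge4$. Since $\kappa_k\ll S_k$, we have $\|Z_k\|\le r_k^{1/10}\beta_k$. Proposition~\ref{prop:level}(a) now gives
\[
 \|K*w_k\|_2\le P_k\bigl(r_k^{1/10}+e^{-L_k}+\beta_k^{1/2}\bigr)\beta_k\le\beta_k/2,
\]
which closes the assumption.

For the higher norm, let $X$ be the flow of $\bar u_k$ from time $t_N$. Set $\hat w=w_k\circ X$ and $\hat U=(DX)^{-1}U_k\circ X$. Then
\[
 \partial_t\hat w+\hat U\cdot\nabla\hat w=-\hat U\cdot\nabla\bar\omega_k(t_N),\qquad
 \|\hat U\|_{H^M(\A)}\le P_k(\|\hat w\|_{H^{M-1}}+\beta_k).
\]
While $\|\hat w\|_{H^M}\le1$, the usual energy estimate and interpolation give
\[
 \frac d{dt}\|\hat w\|_{H^M}\le P_k(\|\hat w\|_{H^{M-1}}+\beta_k)\le\|\hat w\|_{H^M}+P_k(\|\hat w\|_2+\beta_k).
\]
Hence $\|w_k\|_{H^M}\le P_k\beta_k$, which proves the first bound.
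\end{proof}

By Proposition~\ref{prop:level}(a), \eqref{eq:far}, and \eqref{eq:closure}, we have, while $Y^*\le1$,
\begin{equation}\label{eq:system}
 \dot Y_k\le g_kY_k+\sum_{l\ne k}\Gamma_{kl}Y_l+\mathcal E_k,\qquad \sum_k\mathcal E_k\le(Y^*)^{3/2}.
\end{equation}
The term $\Gamma_{kl}Y_l$ bounds the weighted forcing by $v_l$, and $\mathcal E_k$ bounds that by all the $q_l$. By \eqref{eq:relations}, the powers of $k,l$ and the factors $e^{C_1|\kappa_k-\kappa_l|}$ are absorbed in the bounds
\begin{equation}\label{eq:Gamma}
 \Gamma_{kl}\le(r_k/r_l)^{1-o(1)}\quad(l<k),\qquad
 \Gamma_{kl}\le(r_l/r_k)^{2M-1-o(1)}\quad(l>k).
\end{equation}
In particular, $\sum_k\Gamma_{kl}\le1$.

\subsection{One step of the relay}
Consider the condition
\begin{equation}\tag{$\mathrm H_n$}
 Y(t_n)\le2\varpi_n(t_n)|a_n(t_n)|,\qquad Y^*(t_n)\le e^{\Lambda_n}Y(t_n).
\end{equation}
It holds for $n=N$ by the choice of $v_*$.

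\begin{lemma}[Induction step]\label{lem:step}
There are $c,C_2>0$ with the following property. If $n_0<n\le N$, condition $(\mathrm H_n)$ holds, and $Y(t_n)\le e^{-C_2\Lambda_n}$, then $(\mathrm H_{n-1})$ holds and $Y(t_{n-1})\ge e^{c\Lambda_n}Y(t_n)$.
\end{lemma}

\begin{proof}
We first compare the rates on $I_n$. For $k>n$ we have $s_k\ge s_n+(k-n)/10$. For $k<n-1$ we have $|s_k|\ge|s_{n-1}|+1/20$. Since $\Lambda_k/d_k=k^{1+6\delta}$, formula \eqref{eq:g} gives
\[
 g_k\le g_n\quad(k\ge n),\qquad g_k\le g_{n-1}\quad(k<n).
\]
Write $y_0=Y(t_n)$. While $Y^*\le e^{C\Lambda_n}y_0$, the total error in \eqref{eq:system} is at most $e^{-\Lambda_n}y_0$, provided $C_2$ is large. Summing \eqref{eq:system} then gives $Y\le Cy_0E$. By \eqref{eq:gap} and continuity, these bounds hold on all of $I_n$.

Put $\gamma=r_n/r_{n-1}=e^{-L_n}$. Write $\lessapprox$ for an inequality up to a factor $\gamma^{-o(1)}$. Such a factor absorbs $P_n$ and the variation of $\varpi_n,\varpi_{n-1}$ on $I_n$. We sum \eqref{eq:system} over three ranges, using \eqref{eq:Gamma}, and obtain in turn
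\begin{equation}\label{eq:blocks}
\begin{gathered}
 \sum_{k<n}Y_k\lessapprox y_0(E_2+\gamma^{2M-1}E),\qquad
 \sum_{k<n-1}Y_k\lessapprox y_0(E_2+\gamma^{2M}E),\\
 \sum_{k\ge n}Y_k\lessapprox y_0(E_1+E_2+\gamma^{2M}E).
\end{gathered}
\end{equation}
The last bound uses $E_1(t)E_2(s)/E_1(s)\le E_1(t)+E_2(t)$ for $s\le t$. This holds because $\log(E_2/E_1)$ is convex.

Let $v$ solve the unforced linear equation at level $n$, with $v(t_n)=v_n(t_n)$. By \eqref{eq:Gamma}, the state of $v_n-v$ has weighted norm $\lessapprox\gamma y_0E$. The leading term of $f_{n-1,n}[v]$ is
\[
 -\frac{\gamma^{M+2}}{2\pi M}\nabla^\perp\re(\mathfrak mz^{-M}),\qquad\mathfrak m=\int v\,z^M.
\]
The further terms of its Laurent series carry an extra factor $\gamma^M$. So, apart from this leading term, the weighted forcing of level $n-1$ is $\lessapprox y_0(E_2+\gamma^{2M}E)$. The response to that remaining forcing, and to the data at $t_n$, obeys the same bound.

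By \eqref{eq:gap} and $L_n\ll\Lambda_n$, this response is $\lessapprox\gamma^{2M}y_0E_*$ at time $t_{n-1}$. By \eqref{eq:blocks}, so is $\sum_{k\ne n-1}Y_k$. On the other hand, $(\mathrm H_n)$ allows us to apply Lemma~\ref{lem:transfer} to the leading term. Its response $(a',b')$ satisfies
\[
 \varpi_{n-1}|a'|\ge\gamma^{2M-1+o(1)}y_0E_*,\qquad\|b'\|=o(|a'|)
\]
at time $t_{n-1}$. It therefore dominates all other contributions. This proves the first part of $(\mathrm H_{n-1})$, and gives
\[
 Y(t_{n-1})\ge\gamma^{2M}y_0E_*\ge e^{c\Lambda_n}y_0.
\]
The second part follows from these bounds and $Y^*(t_{n-1})\le y_0\max(e^{\Lambda_n},CE_*)$.
\end{proof}

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem~\ref{thm:branch}]
Let $\eta_*$ be the least $\eta$ for which $Y(t_n)=e^{-C_2\Lambda_n}$ for some $n\in[n_0,N]$. For $0\le\eta\le\eta_*$, Lemma~\ref{lem:step} applies at every step. Thus, for $n>n_0$,
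\[
 Y(t_n)\le e^{-c\Lambda_n}e^{-C_2\Lambda_{n-1}}<e^{-C_2\Lambda_n}.
\]
So the equality at $\eta_*$ occurs for $n=n_0$. Define
\[
 a_*=\frac{e^{-C_2\Lambda_{n_0}}}{2\varpi_{n_0}(t_{n_0})},
\]
which is independent of $N$. Fix $\alpha\in[0,1]$. By $(\mathrm H_{n_0})$ and continuity, there is $\eta\le\eta_*$ with $|a_{n_0}(t_{n_0})|=\alpha a_*$. For this choice,
\[
 Y^*(t_{n_0})\le\alpha,\qquad Y^*(t_n)\le e^{(1-C_2)\Lambda_n}.
\]

For $k<N$, extend $w_k$ by zero to $t\le t_N$. For fixed $k$, Lemma~\ref{lem:closure} bounds $w_k$ in $H^M$, and the equation bounds $\partial_tw_k$ in $H^{M-1}$, uniformly in $N$. Along a diagonal subsequence, every $w_k$ converges in $C_tH^{M-1}$. The tails of the sums over levels are uniformly small, so the velocities converge uniformly. Each limiting level is therefore transported by the limiting velocity. Their sum $\omega_\alpha$ is a weak solution, equal to $\bar\omega$ for $t\le0$. It satisfies \eqref{eq:layered} and \eqref{eq:branchbound} by Lemma~\ref{lem:closure}.

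By \eqref{eq:v}, the amplitude $a_{n_0}(t_{n_0})$ is a continuous linear functional of the history of $U_{n_0}$. Its modulus in the limit is $\alpha a_*$. Hence different values of $\alpha$ give different solutions.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $M=j+4$ and $22\delta\le\varepsilon$. Define
\[
 \omega^\alpha(t)=-t_{n_0}\,\omega_\alpha\bigl(t_{n_0}(1-t)\bigr),\qquad t\ge0.
\]

Suppose that a weak solution agrees with $\omega_\alpha$ at some time. By Theorem~\ref{thm:unique} and weak continuity, the two agree backward in time down to the largest strictly smaller multiple of $2\pi/M$, as far as both are defined. The theorem can be applied again from that time. Iteration gives agreement at all earlier times, which is (i).

If two solutions of Theorem~\ref{thm:branch} agreed at a time in $(0,t_{n_0}]$, then Theorem~\ref{thm:unique} would make them agree on this entire interval. So they differ at every such time. They all equal $\bar\omega$ for $t\le0$, and the solution with $\alpha=0$ is $\bar\omega$ itself. This proves (ii).

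Level $k$ lies where $|z|\asymp r_k$ and is bounded by $C\nu_k\le CS_k^{1+22\delta}$. This gives the pointwise bound in (iii). Each level starts from smooth data and moves in its own field plus a field harmonic near its support. It therefore remains smooth. By \eqref{eq:branchbound}, the rescaled level has $C^2$ norm at most $P_k$. In physical variables it is continuous in time in $W^{\sigma,p}$, with norm at most $P_kr_k^{2/p-\sigma}$. These norms are summable when $\sigma<2/p$, which proves (iii).

Finally, \eqref{eq:branchbound} bounds the $C^j$ norm of the physical perturbation of level $k$ by $C\alpha r_k^{3/4}$. Summing gives (iv).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
Fix $T>0$. By scaling and Theorem~\ref{thm:main}(i), the datum $T^{-1}\omega^\alpha(0)$ has only the solution $T^{-1}\omega^\alpha(t/T)$. Thus $\mathcal S_T$ maps all these distinct data to $T^{-1}\omega^0(1)$.
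\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sobolev}]
The solutions $\omega_\alpha$ on $[0,t_{n_0}]$ have the same datum, mean zero, and compact support. They belong to $C_tH^\sigma$ for every $\sigma<1$. Their velocities therefore belong to $C_tH^s$ for every $s<2$. Rescaling time gives any prescribed $T$.

For $s\ge2$, uniqueness follows from Yudovich's argument \cite{Y63,Y95}. Two solutions $u,\tilde u\in C_tH^2$ are bounded and satisfy $\|\nabla u\|_q\le Cq$ for $q\ge2$. Hence $\mathcal D=\|u-\tilde u\|_2^2$ obeys $\dot{\mathcal D}\le Cq\,\mathcal D^{1-1/q}$. If $\mathcal D(0)=0$, then $\mathcal D(t)\le(Ct)^q$. Let $q\to\infty$ for $t<1/C$, and iterate.
\end{proof}

\appendix
\section{The stable two-layer vortex}\label{app:vortex}

We prove Lemma~\ref{lem:vortex}. Let $\Phi$ be smooth and nonincreasing, equal to one on $(-\infty,-1]$ and to zero on $[1,\infty)$. For small $h>0$, set
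\[
 \Theta(r)=2\,\Phi\Bigl(\frac{r-1}h\Bigr)-\frac18\,\Phi\Bigl(\frac{r/4-1}h\Bigr).
\]
Its circulation is zero. The measure $\mu$ has mass $1$ on a layer near $r=1$ and mass $-1/16$ on a layer near $r=4$. As $h\to0$, the angular velocity $\Omega$ tends uniformly to $15/16$ on the first layer and to $0$ on the second.

\subsection{The modes $m\ge2$}
The operator $H_m$ is symmetric for the indefinite form $[\xi,\eta]=\int\xi\bar\eta\,d\mu$. It is therefore also symmetric for the form
\[
 |\xi|_m^2=\bigl[(m^{-1}H_m-\tfrac3{16})\xi,\xi\bigr]
 =\int|\Omega-\tfrac3{16}|\,|\xi|^2\,d|\mu|-\frac1m[G_m\xi,\xi].
\]
The kernel of $G_m$ is at most one. By the Cauchy--Schwarz inequality,
\[
 |[G_m\xi,\xi]|\le\int\frac{d|\mu|}{|\Omega-\frac3{16}|}\cdot\int|\Omega-\tfrac3{16}|\,|\xi|^2\,d|\mu|.
\]
The first factor tends to $\frac43+\frac13<2$. This proves (a).

Parametrize the layers by $r=1+hs$ and $r=4(1+hs)$. Then $L^2(|\mu|)$ becomes a fixed space, and $H_2$ and $Q$ are norm continuous in $h$ up to $h=0$. At $h=0$, the functions with mean zero on the first or second layer are eigenfunctions with eigenvalue $15/8$ or $0$, respectively. The functional $Q$ vanishes on them. On functions with constant values $(\xi',\xi'')$ on the two layers,
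\[
 H_2=\begin{pmatrix}7/8&1/256\\-1/16&1/16\end{pmatrix},\qquad Q=\xi'-\xi'',\qquad
 \lambda_\pm=\frac{15}{64}(2\pm\sqrt3).
\]
The six sets in (c) are then points, approximately $0$, $0.07$, $1$, $2.14$, $13.9$, and $29.9$.

Let $\xi_\pm$ be real eigenvectors for $\lambda_\pm$. Then $R_\pm=Q(\xi_\pm)^2/[\xi_\pm,\xi_\pm]$. The numerators are nonzero, since $(1,1)$ is not an eigenvector. The denominators have the signs of $\lambda_\pm-\frac38$, because $|\xi_\pm|_2^2>0$. Thus $R_+>0>R_-$ at $h=0$. Continuity of isolated parts of the spectrum, and of their projections, gives (c), (d), and the final assertion for small $h>0$.

\subsection{The first mode}
Let $\phi=\psi_1/r$. The first mode of the vorticity perturbation is $r^{-2}(r^3\phi')'$, and $\Theta'=r^{-2}(r^3\Omega')'$. Integrating the linearized equation once in $r$ gives
\[
 \partial_t\phi'=-i\Omega\phi'+i\Omega'\phi,\qquad\phi(t,\infty)=0.
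\]
This is a linear equation with bounded generator for $\phi'\in L^1(0,\infty)$. Differentiation shows that its solution is given by the formula of \cite{SR},
\[
 \phi(t,r)=-\int_r^\infty\bigl(1+it(\Omega(r)-\Omega(s))\bigr)e^{-it\Omega(s)}\phi'(0,s)\,ds.
\]
Hence $\|\phi(t)\|_\infty\le C(1+|t|)\|\xi_1(0)\|_{L^2(|\mu|)}$. Inserting this in $\partial_t\xi_1=-i\Omega\xi_1-ir\phi$ proves (b). \qed

\end{document}
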